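\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\nn}[2]{\|#1\|_{[#2]}}
\newcommand{\hh}[1]{\|#1\|_{H^{1/2}}}

\title[Hyperbolicity of renormalization for multicritical circle maps]
{Uniform hyperbolicity of renormalization for multicritical circle maps with arbitrary irrational rotation number}
\author{Claude}
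\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $C^4$ circle homeomorphisms with $N$ critical points of arbitrary real orders greater than one. For every irrational rotation number, we prove that the derivative of renormalization along the orbit of such a map is uniformly hyperbolic, with exactly $N$ unstable directions. The rates depend only on the critical orders. As an application, every $C^4$ stable vector is tangent to a curve of maps with constant signature.
\end{abstract}

\maketitle

\section{Introduction}

Universality in one-dimensional dynamics is explained by the hyperbolicity of a renormalization operator. For circle homeomorphisms with a critical point this picture was conjectured by Lanford \cite{La}. Yampolsky \cite{Y1,Y2} proved it for analytic maps with one critical point of odd integer order and any irrational rotation number. Orders close to odd integers were treated in \cite{GY1}.

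With $N$ critical points one expects $N$ unstable directions: one for the rotation number and $N-1$ for the relative positions of the critical orbits. The published results that we know of concern analytic maps with two cubic critical points. Periodic combinatorics were handled in \cite{Y3}. Bounded type was handled in \cite{EY}, on the basis of the complex bounds of Estevez, Smania and Yampolsky \cite{ESY}. For the related rigidity theorems see \cite{GMdM,GY2}, and for maps with several breaks see \cite{GGY}.

We prove hyperbolicity for any number of critical points, any real orders, and all irrational rotation numbers, in finite smoothness (Theorem~\ref{main}). The rates do not deteriorate when the partial quotients are large or when critical orbits collide. We also show that the stable vectors are those for which the linearized conjugacy equation can be solved. That equation therefore has exactly $N$ obstructions; one of them is the $(-1)$-measure of Goncharuk and Yampolsky \cite{GnY}.

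The proof does not use complex bounds. Pulling back by $x\mapsto x|x|^{r-1}$ strictly decreases the $H^{3/2}$ seminorm of a vector field whenever $r>1$, and the loss controls the field at all scales near the singularity. This seminorm is the Weil--Petersson norm \cite{NV}, and the inequality replaces the contraction of Thurston's pullback map \cite{DH}. Describing stable vectors by a twisted cohomological equation goes back to work on interval maps \cite{ALM,Sm}. Deducing hyperbolicity from a monotone quadratic form is an idea of Lewowicz \cite{Le}.

Theorem~\ref{main} is a statement about the derivative of renormalization. On the nonlinear side we show that stable vectors integrate to curves of constant signature (Theorem~\ref{deform}). We do not prove here that these curves exhaust the signature class.

\section{Preliminaries}

\subsection{Multicritical circle maps}
Fix $N\ge1$ and real numbers $r_1,\dots,r_N>1$. A \emph{multicritical circle map} is an orientation preserving homeomorphism $f$ of $\TT=\RR/\mathbb Z$ which is a $C^4$ local diffeomorphism away from $N$ cyclically ordered points $c_i$, and which near $c_i$ has the form $f(c_i)+\psi_i|\psi_i|^{r_i-1}$. Here $\psi_i$ is an increasing $C^4$ local diffeomorphism vanishing at $c_i$.

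Fix a set $V=\{v_1,\dots,v_N\}\subset\TT$ and a homeomorphism $P$ which is a $C^\infty$ diffeomorphism off $V$ and satisfies $P(v_i+x)=v_i+x|x|^{r_i-1}$ for small $x$. Let
\[
\cM=\{f=P\circ\varphi:\ \varphi\in\operatorname{Diff}^4_+(\TT)\}.
\]
Every multicritical circle map is $C^4$ conjugate to an element of $\cM$. Indeed, extend the maps $v_i+\psi_i$ to a diffeomorphism $\Psi$. Then $f=h\circ P\circ\Psi$ with $h$ a $C^4$ diffeomorphism, and $h^{-1}fh\in\cM$. For $f\in\cM$ the set of critical values is $V$.

A \emph{curve} in $\cM$ is a family $\varphi_t$ which is continuous in $C^4$ and continuously differentiable in $C^3$. Its \emph{velocity} is the vector field $w=\dot\varphi/D\varphi\in C^3(\TT)$, so that $f_t=f\circ(\id+tw)+o(t)$. Write $f^*\beta=(\beta\circ f)/Df$ and $f_*=(f^*)^{-1}$. Conjugating $f$ by $\id+t\beta$ produces the velocity
\[
\delta\beta=f^*\beta-\beta .
\]

From now on the rotation number $\rho=\rho(f)$ is irrational. By \cite{Yo}, $f$ is topologically conjugate to a rotation. Let $\mu$ be its invariant probability measure and $\dist_\mu$ the corresponding invariant distance. The \emph{signature} of $f$ consists of $\rho$, the orders $r_i$, and the numbers $\mu[v_i,v_{i+1})$.

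The letters $C,c,\kappa>0$ and $\lambda<1$, and the symbols $\lesssim$ and $\asymp$, refer to constants depending only on $P$. Estimates at level $n$ are asserted for $n\ge n_0$. The threshold $n_0$, and the constants denoted by $K$, may also depend on $\rho$ and on a bound for the $C^4$ norms of $\varphi^{\pm1}$. We increase $n_0$ and $\lambda$, and decrease $\kappa$, finitely many times. In particular $Kn\lambda^n$ may be replaced by $\lambda^n$.

\subsection{Real bounds}
Let $p_n/q_n$ be the convergents of $\rho$. Put $f_n=f^{q_n}$ and $\eps_n=|q_n\rho-p_n|$. Denote by $B_n(x,t)$ and $B_n(V,t)$ the closed $t\eps_n$-neighborhoods for $\dist_\mu$, and let $\ell_n(x)=|B_n(x,1)|$. Thus $B_n(x,1)=[f_n^{-1}x,f_nx]$.

Recall that $\eps_{n+2}<\eps_n/2$. An arc of measure $\eps_n$ has $q_{n+1}$ consecutive images with disjoint interiors, and it meets every orbit segment of length $2q_{n+1}$.

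The next lemma is due to Herman \cite{H} and \'Swi\c{a}tek \cite{Sw}; see \cite{EdF,EdFG} for several critical points. We recall the proof to exhibit the dependence of the constants.

\begin{lemma}\label{real}
For $n\ge n_0$ and $x\in\TT$:
\begin{enumerate}
\item[(a)] $|[f_n^{-1}x,x]|\asymp|[x,f_nx]|$. Hence $|[y,f_ny]|\asymp\ell_n(x)$ for $y\in B_n(x,10)$.
\item[(b)] $\ell_{n+k}(x)\lesssim\lambda^k\ell_n(x)$.
\item[(c)] $\ell_{n+1}(v_i)\asymp\ell_n(v_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a quadruple $Q$ cuts its hull $T$ into consecutive intervals $L,I,R$, let $\Cr Q=|L||R|/(|L\cup I||I\cup R|)$. The slope of $P$ on an interval is $\gtrsim$ its slope on any subinterval, so $P$ increases $\Cr$ at most by a bounded factor. If $T$ misses $V$ the factor is at most $e^{C|T|}$, because the Schwarzian derivative $SP$ is bounded above. For $\varphi$ the factor is at most $e^{K|T|^2}$. Consequently, if $T,\dots,f^{k-1}T$ have bounded intersection multiplicity, then
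\begin{equation}\label{cr}
\Cr(f^kQ)\le C\exp\big(K\max_j|f^jT|\big)\Cr Q.
\end{equation}
We run the argument twice. The first time the constants depend on $K$, and (b) shows that $\ell_n\to0$ uniformly. The second time, for $n\ge n_0$, the exponential in \eqref{cr} is at most $2$.

(a) Let $Q(x)=(f_n^{-1}x,x,f_nx,f_n^2x)$, and let $x_0$ minimize $m(x)=|[x,f_nx]|$. Then $\Cr Q(x_0)\ge1/4$. By \eqref{cr}, $\Cr Q(f_n^{-k}x_0)\gtrsim1$ for $k\le5$, so $m(f_n^{-k}x_0)\asymp m(x_0)$ for these $k$. Any $x$ has an iterate $x'=f^jx$, $j<2q_{n+1}$, between $f_n^{-4}x_0$ and $f_n^{-3}x_0$. The three intervals of $Q(x')$ have lengths at least $m(x_0)$ and total length $\lesssim m(x_0)$. Hence $\Cr Q(x)\gtrsim\Cr Q(x')\gtrsim1$, which says that $m(x)\lesssim m(f_n^{\pm1}x)$.

(b) Since $B_n(x,1)\supset B_{n+2}(x,2)$, part (a) gives $\ell_n\ge(1+c)\ell_{n+2}$.

(c) It suffices to treat the critical point $z_0=f^{-1}v_i$. Put $z_k=f_{n+1}^{-k}z_0$ and $b_k=|z_k-z_0|$. By (a), $b_1\asymp\ell_{n+1}(z_0)$ and $b_{k+1}\lesssim b_k$. Fix a large $A$, and suppose that $\ell_n(z_0)/b_1$ is much larger than $A$. Then there are $k<k'$ with $z_{k'}\in[z_0,f_nz_0]$, $b_k\asymp b_{k'}\asymp Ab_1$ and $b_{k'-1}\ge2b_k$. For $Q=(z_0,z_1,z_k,z_{k'})$ we get $\Cr(fQ)\lesssim A^{-r_i}$ and $\Cr(f_{n+1}Q)\gtrsim A^{-1}$. Since $r_i>1$, this contradicts \eqref{cr} when $A$ is large.
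\end{proof}

Let $d_*\ge1/K$ be so small that the $2d_*$-neighborhood of $V$ lies in $B_{n'}(V,1)$, for a level $n'$ from which Lemma~\ref{real} holds, and so that in this neighborhood
\begin{equation}\label{schw}
|Sf^{-1}|\lesssim\dist(\cdot,V)^{-2},\qquad |DSf^{-1}|\lesssim\dist(\cdot,V)^{-3}.
\end{equation}
This is possible by the chain rule for $\varphi^{-1}\circ P^{-1}$. Increase $n_0$ so that $\ell_{n_0}\le d_*$ everywhere.

\begin{lemma}\label{koebe}
Let $n\ge n_0$, and suppose that $\dist_\mu(f^ly,V)\ge3\eps_n$ for $1\le l\le m$. Put $J_l=B_n(f^ly,1)$ and $d_l=\dist(J_l,V)$.
\begin{enumerate}
\item[(a)] We have $m\le 2q_{n+1}$, and $J_0,\dots,J_m$ have bounded intersection multiplicity.
\item[(b)] If $l\ge1$, $d_l\le d_*$, and $v_i$ is the critical value nearest to $J_l$, then $d_l\gtrsim\ell_n(v_i)$ and $|J_l|/d_l\lesssim(\ell_n(v_i)/d_l)^\kappa$.
\item[(c)] Put $s_l=|J_l|^2/d_l^2$ if $d_l\le d_*$, and $s_l=K|J_l|^2$ otherwise. Then $\sum_{l=1}^m s_l\lesssim1$.
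\item[(d)] After affine rescaling of $J_0$ and $J_l$ to $[0,1]$, the map $f^l:J_0\to J_l$ and its inverse are bounded in $C^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is combinatorial. For (b), let $k\le n$ be the largest level with $f^ly\in B_k(v_i,4)$. By Lemma~\ref{real} we have $d_l\asymp\ell_k(v_i)$, $|J_l|\lesssim\lambda^{n-k}d_l$, and $\ell_n(v_i)\gtrsim c^{\,n-k}d_l$.

The intervals with $d_l\asymp d\le d_*$ have total length $\lesssim d$. Summing (b) over dyadic $d$ bounds their contribution to (c). The other intervals contribute at most $K\lambda^n$.

The map $f^l$ is a diffeomorphism on $B_n(y,2)$, and $J_l$ has definite space inside the image. The real Koebe principle \cite[Chapter IV]{dMvS} bounds its distortion on $J_0$. Let $F$ be the rescaled inverse. By \eqref{schw} and the chain rule, $|SF|\lesssim\sum s_l\lesssim1$. The function $z=(DF)^{-1/2}\asymp1$ solves $z''+\frac12SF\,z=0$, so $F$ is bounded in $C^3$. The same holds for all partial compositions. Differentiating the chain rule now bounds $DSF$, and hence $D^4F$.
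\end{proof}

\subsection{Renormalization and its derivative}
To follow several critical points through their collisions, one keeps the diffeomorphic factors of the return maps separate, as in \cite{Y3,EY}.

\begin{definition}
A \emph{branch of level $n$} is a map $\Phi=\varphi\circ f^m$ restricted to $J_0=B_n(y,1)$, where $m\ge0$,
\[
y,\ f^{m+1}y\in B_n(V,4),\qquad \dist_\mu(f^ly,V)\ge3\eps_n\quad\text{for }1\le l\le m .
\]
The \emph{renormalization} $\cR^nf$ is the family of all branches of level $n$, taken up to rescaling at each of the $N$ critical values.
\end{definition}

Thus $\Phi$ is a diffeomorphism of bounded geometry from an interval near some $v_i$ to an interval near some $v_j$, and $f^{m+1}=P\circ\Phi$. Rescaling by the factor $e^{u_j}$ at $v_j$ acts by $e^{u_j/r_j}$ on the range of $\Phi$, so that $P$ is unchanged.

Along a curve with velocity $w$, the branch varies as $\Phi\circ(\id+tX)+o(t)$, where $X=\sum_{l=0}^m(f^l)^*w$. For $u\in\RR^N$ let $E_u$ be a smooth field, linear in $u$, which equals $u_i(y-v_i)$ near $v_i$. Then $\delta E_u\in C^3$. Rescaling at the rates $u_i$ replaces $X$ by
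\[
X^u=\sum_{l=0}^m(f^l)^*(w-\delta E_u)=X+E_u-(f^{m+1})^*E_u .
\]
The scale invariant $C^3$ norm of a field on an interval $J$ is
\[
|X|_J=\max_{0\le a\le3}|J|^{a-1}\sup_J|D^aX|.
\]

\begin{definition}
The \emph{norm of $D\cR^n(f)\,w$} is the seminorm
\[
\nn wn=\min_{u\in\RR^N}\ \sup_{\text{branches of level }n}|X^u|_{J_0}.
\]
\end{definition}

\begin{remark}
Cut an orbit at its visits to $B_n(V,4)$. This shows that, in the coordinate $\varphi$, the usual commuting pair $(f^{q_{n+1}},f^{q_n})$ at a critical point is locally a composition of boundedly many branches and power maps. Hence the derivative of the normalized pair has uniform norm $\lesssim\nn wn$.
\end{remark}

\section{Hyperbolicity of renormalization}

\subsection{The main theorem}
Let
\[
E^s(f)=\{w\in C^3(\TT):\ \sup_{n\ge n_0}\nn wn<\infty\}.
\]

\begin{theorem}[{\bf Uniform hyperbolicity}]\label{main}
For all $N\ge1$ and $r_1,\dots,r_N>1$ there exist an integer $M$ and a constant $C$ with the following property. Let $f\in\cM$ have irrational rotation number. Then $E^s(f)$ is a closed subspace of codimension exactly $N$. For any complement $E^u$ there is $n_1$ such that, for all $w^s\in E^s(f)$ and $0\ne w^u\in E^u$:
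\begin{enumerate}
\item $\nn{w^s}{n+M}\le\frac13\nn{w^s}{n}$ for $n\ge n_0$;
\item $\nn{w^u}{n+M}\ge3\nn{w^u}{n}>0$ for $n\ge n_1$;
\item $\nn{w^s}{n+4}+\nn{w^u}{n-4}\le C\nn{w^s+w^u}{n}$ for $n\ge n_1$.
\end{enumerate}
\end{theorem}

Item (3) says that the splitting is uniformly transverse, up to a fixed shift of levels. Together with (2), it shows that $\nn wn\ge c_f\,3^{n/M}\dist(w,E^s(f))$ for all $w$ and all large $n$, with $c_f>0$.

The rates in Theorem~\ref{main} come from the following estimate.

\begin{lemma}[{\bf Main Lemma}]\label{mainlemma}
For $w\in C^3(\TT)$, $j\ge n_0$ and $n\ge j+8$,
\[
\sum_{k=j+4}^{n-4}\nn wk^2\lesssim\nn wj^2+\nn wn^2 .
\]
\end{lemma}

\subsection{An energy inequality}
Let $H=H^{3/2}(\TT)$, with $\langle\alpha,\beta\rangle=\int\alpha\,(|D|^3+1)\beta$. Let $H_0$ be the subspace of fields vanishing on $V$; it has codimension $N$. Since $H^{-3/2}$ contains no derivative of a Dirac mass, $C_c^\infty(\TT\setminus V)$ is dense in $H_0$. For a set $J$ put
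\[
\av_J(\beta)^2=\frac1{|J|}\int_J\beta^2,\qquad
[\beta]_J^2=\iint_{J\times J}\frac{(\beta(x)-\beta(y))^2}{(x-y)^2},\qquad
\nu_J=\av_J+[\,\cdot\,]_J .
\]
Suppose every point of $\TT$ lies in some member $J$ of a family of intervals, at distance $\gtrsim|J|$ from its ends. Splitting the double integral gives
\begin{equation}\label{cover}
\hh\beta^2\lesssim\sum_J\nu_J(\beta)^2 .
\end{equation}

Let $u_i(y)=\beta(v_i+y)/y$. Consider the sets $A_a=\{2^{-a-2}\le|y|\le2^{-a}\}$ for $a\ge a_0$, where $a_0$ is large and fixed. Put $g_{i,a}=[u_i]^2_{A_a}$, and let $\bar u_{i,a}$ be the mean of $u_i$ on $A_a$. Define
\[
G(\beta)=\hh\beta^2+\sum_{i,a}g_{i,a},
\]
and let $\cG$ be the Hilbert space of fields with $G(\beta)<\infty$. Consecutive sets $A_a$ overlap. So, dropping the index $i$,
\begin{equation}\label{means}
\av_{A_a}(u-\bar u_a)^2\lesssim g_a,\qquad
|\bar u_{a+1}-\bar u_a|^2\lesssim g_a+g_{a+1},\qquad
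|\bar u_a|^2\lesssim a\,G(\beta).
\end{equation}
Put $t_a=g_a^{1/2}+|\bar u_a|$. Then $\nu_{v+A_a}(\beta)\lesssim2^{-a}t_a$. Near $v$ we have $P^*\beta(v+x)=x\,u(x|x|^{r-1})/r$. Summing over the sets $A_b$, we get for $J=(v-2^{-a},v+2^{-a})$
\begin{equation}\label{ball}
\nu_J(\beta)\lesssim\sum_{b\ge a}2^{-b}t_b,\qquad
\nu_{P^{-1}J}(P^*\beta)\lesssim\sum_{b\ge a}2^{-b/r}t_b .
\end{equation}
Taking $a$ large and using \eqref{cover}, we obtain for every $\eta>0$
\begin{equation}\label{Pstar}
\hh{P^*\beta}^2\le\eta\,G(\beta)+C_\eta\hh\beta^2 .
\end{equation}
In particular $\delta:\cG\to H^{1/2}$ is bounded.

\begin{lemma}\label{energy}
The space $H_0$ is contained in $\cG$, the operator $f^*:H_0\to H$ is bounded, and
\[
\|f^*\beta\|_H^2\le\|\beta\|_H^2-c\,G(\beta)+K\hh\beta^2\qquad(\beta\in H_0).
\]
\end{lemma}

\begin{proof}
By density we may take $\beta\in C^\infty_c(\TT\setminus V)$. Write $\cD(g)=\int g\,|D|g$, so that $\|\beta\|_H^2=\cD(\beta')+\|\beta\|_{L^2}^2$.

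\smallskip\emph{Step 1: the power map on the line.}
Let $p(x)=x|x|^{r-1}$ and $\beta(y)=y\,u_\pm(\log|y|)$, where $\pm$ is the sign of $y$. Put $u_e=(u_++u_-)/2$ and $u_o=(u_+-u_-)/2$. The form $\cD$ is the Dirichlet integral of the harmonic extension to the upper half-plane, which the logarithm maps to a strip of width $\pi$. We have $\beta'=u_\pm+u_\pm'$, and $p^*\beta$ corresponds to the functions $u_\pm(rs)/r$. The Fourier transform in the strip therefore gives
\[
\cD\big((p^*\beta)'\big)=\frac1\pi\int_\RR\big(m_r^e\,|\hat u_e|^2+m_r^o\,|\hat u_o|^2\big)\,d\xi ,
\]
where
\[
m_r^e=(r^{-2}+\xi^2)\,\xi\tanh\frac{\pi r\xi}2,\qquad
m_r^o=(r^{-2}+\xi^2)\,\xi\coth\frac{\pi r\xi}2 .
\]
The case $r=1$ is $\cD(\beta')$.

Clearly $m^o_r$ decreases strictly with $r$. For $\xi>0$ we have $m_r^e=\xi^3h(r\xi)$ with $h(t)=(1+t^{-2})\tanh(\pi t/2)$. Since $\sinh\pi t\ge\pi t+\pi^3t^3/6$,
\[
\frac{h'(t)}{h(t)}=\frac{\pi}{\sinh\pi t}-\frac2{t(1+t^2)}<0 .
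\]
So $m_r^e$ decreases strictly as well. As $|\xi|\to\infty$, both $m_1^e-m_r^e$ and $m_1^o-m_r^o$ are asymptotic to $(1-r^{-2})|\xi|$. As $\xi\to0$, they are asymptotic to $\frac\pi2(1-r^{-1})\xi^2$ and $\frac2\pi(1-r^{-3})$, respectively. Hence
\[
m_1^e-m_r^e\asymp\min(\xi^2,|\xi|),\qquad m_1^o-m_r^o\asymp1+|\xi| .
\]
The form $\iint_{|s-t|\le\log4}(u(s)-u(t))^2(s-t)^{-2}$ has symbol $\asymp\min(\xi^2,|\xi|)$. Pairs of points of $A_a$ with opposite signs are controlled by this form together with $\|u_o\|_{L^2}^2$. We conclude that
\begin{equation}\label{line}
\cD(\beta')-\cD\big((p^*\beta)'\big)\ge c\sum_a[\beta(y)/y]_{A_a}^2 .
\end{equation}

\smallskip\emph{Step 2: diffeomorphisms.}
Let $\psi$ be a $C^4$ circle diffeomorphism. We claim that
\begin{equation}\label{diffeo}
\big|\,\|\psi^*\alpha\|_H^2-\|\alpha\|_H^2\big|\le K_\psi\hh\alpha^2 .
\end{equation}
Note that a kernel in $C^1(\TT^2)$ defines a bounded bilinear form on $H^{-1/2}$. Put $\gamma=\psi^*\alpha$, $\omega=D^2\psi/D\psi\in C^2$, and $g=\alpha'\circ\psi=\gamma'+\omega\gamma$. Changing variables in the double integral for $\cD$ gives
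\[
\cD(\alpha')=\cD(g)+\frac1{2\pi}\iint(g(x)-g(y))^2\,b(x,y),\qquad
b=\partial_x\partial_y\log\frac{\sin\pi(\psi x-\psi y)}{\sin\pi(x-y)} .
\]
The kernel $b$ is $C^1$ and has zero integral in each variable. So the last term is $O(\|g\|^2_{H^{-1/2}})=O(\hh\gamma^2)$. Next,
\[
\cD(g)-\cD(\gamma')=\cD(\omega\gamma)-2\int\omega'\gamma\,|D|\gamma-2\int\omega\gamma'\,|D|\gamma .
\]
The first two terms on the right are $O(\hh\gamma^2)$. In the third, $|D|\gamma$ is the Hilbert transform of $\gamma'$. Symmetrizing, this term becomes a form in $\gamma'$ whose kernel is a multiple of $(\omega(x)-\omega(y))\cot\pi(x-y)\in C^1$. This proves \eqref{diffeo}.

\smallskip\emph{Step 3: localization.}
Take smooth functions with $\sum_{i=0}^N\chi_i^2=1$. For $i\ge1$ let $\chi_i=1$ on the $2^{-a_0}$-neighborhood of $v_i$, with support in the region where $P^{-1}$ is a power map. The double commutators $[\chi_i,[\chi_i,|D|^3]]$ have order one, so
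\[
\|\beta\|_H^2=\sum_i\|\chi_i\beta\|_H^2+O(\hh\beta^2).
\]
The same holds for $P^*\beta$ with the smooth functions $\chi_i\circ P$.

For $i\ge1$, the forms $\cD((\cdot)')$ on the circle and on the line differ by a smooth kernel, and we apply \eqref{line} to $\chi_i\beta$. To $\chi_0\beta$ we apply \eqref{diffeo}, with a smooth diffeomorphism that agrees with $P$ near the support of $\chi_0\circ P$. Finally we apply \eqref{diffeo} to $\varphi$. The result is
\[
\|f^*\beta\|_H^2\le\|\beta\|_H^2-c\sum g_{i,a}+K\hh\beta^2+K\hh{P^*\beta}^2,
\]
and \eqref{Pstar} finishes the proof.
\end{proof}

The dynamics lets us absorb the error term.

\begin{lemma}\label{absorb}
For every $\eta>0$ there is $K_\eta$ such that
\[
\hh\beta^2\le\eta\,G(\beta)+K_\eta\hh{\delta\beta}^2\qquad(\beta\in\cG).
\]
\end{lemma}

\begin{proof}
Fix $n\ge n_0$. Given $x$, let $m\ge0$ be least such that $y=f^{-m}x$ satisfies $\dist_\mu(y,V)<3\eps_n$. Lemma~\ref{koebe} applies. On $J=B_n(x,1)=f^mJ_0$ we have
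\[
\beta=f^m_*\Big(\beta+\sum_{l<m}(f^l)^*\delta\beta\Big).
\]
By \eqref{means}, \eqref{ball} and Lemma~\ref{real}(c), $\nu_{J_0}(\beta)^2\le Kn|J_0|^2G(\beta)$. Hence
\[
\nu_J(\beta)^2\le Kn|J|^2G(\beta)+K_n\hh{\delta\beta}^2 .
\]
Each $x$ is well inside its interval $J$. Choose a cover of $\TT$ of multiplicity two by intervals of radius $c|J|$ about the points $x$. The corresponding intervals $J$ satisfy the hypothesis of \eqref{cover}, and $\sum|J|\lesssim1$. Thus $\sum|J|^2\le K\lambda^n$. It remains to take $n$ large.
\end{proof}

Expanding $\|f^*\beta\|_H^2=\|\beta+\delta\beta\|_H^2$ and combining the two lemmas, we obtain our basic inequality:
\begin{equation}\label{basic}
c\,G(\beta)+\|\delta\beta\|_H^2+2\langle\beta,\delta\beta\rangle\le K\hh{\delta\beta}^2\qquad(\beta\in H_0).
\end{equation}

\subsection{Proof of Lemma \ref{mainlemma}}
A \emph{bump of level $n$ and size $s$} is a $C^3$ field $e$ supported in $B_n(V,4)$ such that $|e|_{B_n(v_i,4)}\le s$ for all $i$. We need three more lemmas.

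\begin{lemma}\label{bump}
A bump $e$ of level $n\ge n_0$ and size $s$ satisfies
\[
\|e\|_H\lesssim s,\qquad \hh e\le K\lambda^ns,\qquad |\langle\beta,e\rangle|\lesssim s\,G(\beta)^{1/2}.
\]
Consequently, if $\beta\in H_0$ and $\delta\beta$ is a sum of at most three bumps of levels $\ge n_0$ and total size $s$, then $G(\beta)\lesssim s^2$.
\end{lemma}

\begin{proof}
The first two bounds follow by scaling. For the third, let $s=1$, and let $e$ be supported within distance $\ell=2^{-a}\asymp\ell_n(v_i)$ of $v_i$. The function $(|D|^3+1)e$ has $L^2$ norm $\lesssim\ell^{-3/2}$. At distance $d\ge2\ell$ from $v_i$ it is $\lesssim\ell^2/d^4$.

Subtract from $\beta$ the field $E_u$ with $u_i=\bar u_{i,a}$ and the other entries zero. This changes the pairing by $O(\ell^2|u|)=O(G^{1/2})$. By \eqref{means}, the difference $\beta-E_u$ has root mean square $\lesssim2^b\ell\sqrt b\,G^{1/2}$ on the interval of radius $2^b\ell$ about $v_i$, for $b\ge1$. So its pairing with $e$ is $\lesssim\sum_b4^{-b}\sqrt b\,G^{1/2}$.

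The last assertion follows from \eqref{basic}.
\end{proof}

\begin{lemma}\label{local}
For $w\in C^3$ and $n\ge n_0$ there is $\beta_n\in C^3$, equal to some $E_u$ on $B_n(V,3)$, such that $w_n=w-\delta\beta_n$ is a bump of level $n$ and size $\lesssim\nn wn$. Moreover, $\nn{w_n}k=\nn wk$ for $k\ge n+2$.
\end{lemma}

\begin{proof}
Subtracting $\delta E_u$ from $w$, we may assume that the minimum defining $\nn wn$ is attained at $u=0$. Let $0\le\chi\le1$ equal $1$ on $B_n(V,3)$ and be supported in $B_n(V,4)$, with $|D^a\chi|\lesssim\ell_n(v_i)^{-a}$ near $v_i$ for $a\le3$. Put
\[
\beta=-\sum_{m\ge0}\ \prod_{l=0}^m(1-\chi\circ f^l)\,(f^m)^*w .
\]
This is a finite sum of $C^3$ fields. It vanishes on $B_n(V,3)$ and satisfies $\beta=(1-\chi)(f^*\beta-w)$. Therefore
\[
w-\delta\beta=\chi\,(w-f^*\beta)=\chi\sum_{m\ge0}\pi_m\sum_{l=0}^m(f^l)^*w,\qquad
\pi_m=\chi\circ f^{m+1}\prod_{l=1}^m(1-\chi\circ f^l).
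\]
If $y$ is in the support of $\chi\pi_m$, then $(y,m)$ defines a branch of level $n$, and the inner sum is its variation $X$.

An orbit segment of length $2q_{n+1}+1$ visits $B_n(V,4)$ boundedly often. So near each $y$ only boundedly many $\pi_m$ are non-zero, and each has boundedly many non-constant factors. After rescaling, these factors are bounded in $C^3$ by Lemma~\ref{koebe}(d). For the factor $\chi\circ f^{m+1}=(\chi\circ P)\circ\Phi$ we also use that $\chi$ is constant near $V$. This bounds the size of the bump.

Finally, on a branch of level $k\ge n+2$ the field $\delta\beta_n$ has variation $(f^{m+1})^*\beta_n-\beta_n$. Both $J_0$ and $f^{m+1}J_0$ lie in $B_n(V,3)$, so this variation is a rescaling.
\end{proof}

The third lemma bounds a renormalized perturbation in $C^3$ by a rough solution of the cohomological equation. No analysis of almost parabolic passages is needed. Let $a_i(k)=\lfloor-\log_2\ell_k(v_i)\rfloor$ and
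\[
\Gamma_k(\beta)=\lambda^kG(\beta)^{1/2}+\sum_{i,a}2^{-\kappa|a-a_i(k)|}\,g_{i,a}^{1/2}.
\]
By Lemma~\ref{real}(b), $a_i(k)$ takes each value boundedly often. Hence
\begin{equation}\label{gamma}
\sum_{k\ge n_0}\Gamma_k(\beta)^2\lesssim G(\beta).
\end{equation}
Also let $\theta_k(w)$ be the supremum of $\sum_{l=0}^m|J_l|^2\sup_{J_l}|D^3w|$ over all branches of level $k$. Lemmas~\ref{real}(b) and \ref{koebe}(a) give
\begin{equation}\label{theta}
\theta_k(w)\le K\lambda^k\|w\|_{C^3},\qquad \theta_k(e)\lesssim\lambda^{k-j}s
\end{equation}
for any $w\in C^3$ and any bump $e$ of level $j\le k$ and size $s$.

\begin{lemma}\label{regular}
Let $k\ge n_0$, $\beta\in\cG$ and $\delta\beta=w-e$. Assume that $w\in C^3$, that $e$ is supported in $B_k(V,1)$, and that $|e|\le\sigma\ell_k(v_i)$ near each $v_i$. Then
\[
\nn wk\lesssim\theta_k(w)+\sigma+\Gamma_k(\beta).
\]
This bound is achieved by a rescaling $u$ with $|u|\le K\sqrt k\,G(\beta)^{1/2}$.
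\end{lemma}

\begin{proof}
Let $\Gamma=\Gamma_k(\beta)$ and $u_i=\bar u_{i,a_i(k)}$. Replace $\beta$ by $\beta-E_u$ and $w$ by $w-\delta E_u$. The numbers $g_{i,a}$ do not change, and $\theta=\theta_k(w)$ changes by at most $K\lambda^k|u|\lesssim\Gamma$. The means now vanish at the scales $a_i(k)$, so \eqref{means} gives
\begin{equation}\label{weights}
\sum_{i,a}2^{-\kappa|a-a_i(k)|}\,t_{i,a}\lesssim\Gamma .
\end{equation}
Fix a branch of level $k$, with the notation of Lemma~\ref{koebe}. We must bound $|X|_{J_0}$. By \eqref{ball} and \eqref{weights},
\begin{equation}\label{ends}
b:=\frac{\av_{J_0}(\beta-e)}{|J_0|}\lesssim\Gamma+\sigma,\qquad
\frac{\av_{J_m}(f^*\beta)}{|J_m|}\lesssim\Gamma .
\end{equation}

Define $C^3$ fields $\zeta_l$ on $J_l$ by $\zeta_0=0$ and $\zeta_l=f_*(\zeta_{l-1}+w)$. Since $e$ vanishes on $J_1,\dots,J_m$,
\begin{equation}\label{zeta}
\zeta_l=\beta-f^l_*(\beta-e)\qquad(1\le l\le m).
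\end{equation}
Differentiating the chain rule for the Schwarzian derivative gives
\[
\zeta_l'''=\big((\zeta_{l-1}+w)'''\circ f^{-1}\big)(Df^{-1})^2-2\,Sf^{-1}\,\zeta_l'-(Sf^{-1})'\,\zeta_l .
\]
Let $\tau=\max_l|J_l|^2\sup|\zeta_l'''|$. Iterating this identity, and using \eqref{schw} and bounded distortion, we get
\[
\tau\lesssim\theta+\sum_{l=1}^ms_l\Big(\sup|\zeta_l'|+\frac{\sup|\zeta_l|}{d_l}\Big).
\]
For every $\eta>0$ we have the interpolation inequalities
\[
\sup|\zeta_l'|\le\eta\tau+\frac{C_\eta}{|J_l|}\min_{z\in\RR}\av_{J_l}(\zeta_l-z),\qquad
\sup|\zeta_l|\le\av_{J_l}(\zeta_l)+|J_l|\sup|\zeta_l'| .
\]
Since $\sum s_l\lesssim1$ and $|J_l|\lesssim d_l$, the term $\eta\tau$ is absorbed when $\eta$ is small. By \eqref{zeta},
\[
\tau\lesssim\theta+b+\sum_{l=1}^ms_l\Big(\frac{[\beta]_{J_l}}{|J_l|}+\frac{\av_{J_l}(\beta)}{d_l}\Big).
\]

Consider the terms for which $J_l$ is near $v_i$ and $d_l\asymp d=2^{-a}\le d_*$. These intervals have bounded multiplicity and lie in a union $U$ of boundedly many consecutive sets $v_i+A_{a'}$. By the Cauchy--Schwarz inequality, these terms contribute
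\[
\lesssim\Big(\sum s_l\Big)^{1/2}\,\frac{\nu_U(\beta)}d
\lesssim\Big(\frac{\ell_k(v_i)}d\Big)^{\kappa/2}\sum_{|a'-a|\le C}t_{i,a'},
\]
where we used Lemma~\ref{koebe}(b). By \eqref{weights}, the sum over $a$ and $i$ is $\lesssim\Gamma$. The terms with $d_l>d_*$ contribute at most $K\lambda^{k/2}\hh\beta\lesssim\Gamma$. Thus $\tau\lesssim\theta+\sigma+\Gamma$.

On $J_m$ we have
\[
f^m_*X=\zeta_m+w=f^*\beta-f^m_*(\beta-e).
\]
The middle expression bounds the third derivative of this field. The last expression, with \eqref{ends}, bounds its mean square. So $|f^m_*X|_{J_m}\lesssim\theta+\sigma+\Gamma$, and Lemma~\ref{koebe}(d) transfers the bound to $J_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mainlemma}]
Write $x_k=\nn wk$. With the notation of Lemma~\ref{local}, the field $\beta=\beta_n-\beta_j$ lies in $H_0$ and satisfies $\delta\beta=w_j-w_n$. By Lemma~\ref{bump},
\begin{equation}\label{cauchy}
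G(\beta_n-\beta_j)\lesssim x_j^2+x_n^2 .
\end{equation}
For $j+4\le k\le n-4$ the bump $w_n$ is supported in $B_k(V,1)$. Lemma~\ref{regular} and \eqref{theta} give
\[
x_k=\nn{w_j}k\lesssim\lambda^{k-j}x_j+\lambda^{n-k}x_n+\Gamma_k(\beta).
\]
Square, sum over $k$, and use \eqref{gamma} and \eqref{cauchy}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\smallskip\emph{Step 1: the rates.}
Let $x_k=\nn wk$ and $\Sigma_t=\sum_{|l|\le t}x_{k+4l}^2$. As long as all indices are at least $n_0$, the Main Lemma gives $\Sigma_t\le C(\Sigma_{t+1}-\Sigma_t)$. Hence
\[
x_k^2\le\Big(\frac C{C+1}\Big)^t\Sigma_t\le C\Big(\frac C{C+1}\Big)^t\big(x_{k-4t-4}^2+x_{k+4t+4}^2\big).
\]
So there is $M\ge4$, depending only on $P$, such that
\begin{equation}\label{three}
4x_{n+M}\le x_n+x_{n+2M}\qquad(n\ge n_0).
\end{equation}

If $x_{n+M}>x_n$, then $x_{n+2M}>3x_{n+M}$, and the growth continues forever. For $w\in E^s$ this cannot happen. Then $x_{n+2M}\le x_{n+M}$, and \eqref{three} gives (1).

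If $w\notin E^s$, then every residue class modulo $M$ contains some $n\ge n_0$ with $x_{n+M}>x_n$. Otherwise the sequence would be bounded along that class, and hence bounded by the Main Lemma. The inequality $x_{n+M}>x_n$ is an open condition on $w$. Thus (2) follows by compactness on any finite-dimensional subspace meeting $E^s$ trivially.

\smallskip\emph{Step 2: the cohomological equation.}
We claim that
\begin{equation}\label{coh}
E^s(f)=\{w\in C^3:\ w=\delta\beta\text{ for some }\beta\in\cG\}.
\end{equation}
If $w=\delta\beta$, then $\nn wk\to0$ by Lemma~\ref{regular}, \eqref{gamma} and \eqref{theta}.

Conversely, let $w\in E^s$. Then $x_n\to0$ by (1). By \eqref{cauchy}, the fields $\beta_n$ converge in $\cG$ to some $\beta$. Since $\|w_n\|_H\to0$, we get $\delta\beta=w$. The solution is unique by Lemma~\ref{absorb}, so it depends linearly on $w$. Applying \eqref{basic} to $\beta_n$ and passing to the limit with Lemma~\ref{bump}, we find
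\begin{equation}\label{limit}
c\,G(\beta)+\|w\|_H^2+2\langle\beta,w\rangle\le K\hh w^2 .
\end{equation}
Here $|\langle\beta,w\rangle|\lesssim\|\beta\|_{L^2}\|w\|_{C^3}$. It follows that
\begin{equation}\label{apriori}
G(\beta)\le K\|w\|_{C^3}^2 .
\end{equation}
Taking weak limits in $\cG$, we see that $E^s$ is closed.

\smallskip\emph{Step 3: the codimension is at most $N$.}
Let $W\subset C^3$ have dimension $N+1$. For $\epsilon>0$ consider $T=(1+\epsilon)-f^*:H_0\to H$. By Lemma~\ref{energy},
\[
\langle T\beta,\beta\rangle\ge\epsilon\|\beta\|_H^2-K\hh\beta^2 .
\]
The embedding $H\subset H^{1/2}$ is compact. So $T$, followed by the orthogonal projection onto $H_0$, is Fredholm of index $0$. Hence $T$ has index $-N$, and the map $(\beta,w)\mapsto T\beta+w$ on $H_0\oplus W$ has index $1$.

Thus there is a pair $(\beta,w)\ne0$ with $\delta\beta=\epsilon\beta+w$. By \eqref{basic},
\[
c\,G(\beta)+2\langle\beta,w\rangle\le K\hh{\epsilon\beta+w}^2 .
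\]
For small $\epsilon$ this gives $G(\beta)\le K\|w\|_{C^3}^2$. So $w\ne0$, and we normalize $\|w\|_{C^3}=1$. Letting $\epsilon\to0$ and taking a weak limit in $\cG$, we obtain a non-zero element of $W\cap E^s$.

\smallskip\emph{Step 4: the codimension is at least $N$.}
Suppose it is smaller. Let $W_k$ be the space of trigonometric polynomials of degree at most $k$. Fix trigonometric polynomials $\gamma_i$ equal to $1$ at $v_i$ and to $0$ on the rest of $V$. For large $k$,
\[
\dim(W_k\cap E^s)>\dim W_k-N=\dim(W_k\cap H_0).
\]
So there is a non-zero $w^k=\delta\beta^k\in W_k\cap E^s$ with $\langle\beta^k,\gamma\rangle=0$ for all $\gamma\in W_k\cap H_0$. Normalize so that $G(\beta^k)+\|w^k\|_H^2=1$, and pass to a subsequence with $\beta^k\to\beta$ weakly in $\cG$.

The distribution $(|D|^3+1)\beta$ annihilates all trigonometric polynomials vanishing on $V$. It is therefore a combination of Dirac masses on $V$. Hence $\beta\in H$, and $\beta$ is continuous. Since $G(\beta)<\infty$, it vanishes on $V$ by \eqref{means}. Thus $\langle\beta,\beta\rangle=0$.

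It follows that $w^k\to0$ weakly in $H^{1/2}$. Being bounded in $H$, the fields $w^k$ tend to zero in $H^{1/2}$ and uniformly. Moreover,
\[
\langle\beta^k,w^k\rangle=\sum_iw^k(v_i)\langle\beta^k,\gamma_i\rangle\to0 .
\]
Now \eqref{limit} contradicts the normalization. So the codimension is exactly $N$, and (2) holds by Step 1.

\smallskip\emph{Step 5: transversality.}
Let $w=w^s+w^u$, and mark the objects attached to $w^s$ and $w^u$ by superscripts. Put $j=n-4-tM$, with $t\ge1$ to be chosen, and let $n'\ge n+8$. The field $\beta=\beta_n-\beta_j^u-\beta_{n'}^s$ satisfies
\[
\delta\beta=w_j^u-w_n+w_{n'}^s .
\]
By Lemma~\ref{bump}, $G(\beta)^{1/2}\lesssim x^u_j+x_n+x^s_{n'}$.

Apply Lemma~\ref{regular} at level $n-4$ to $w^u_j$, and at level $n+4$ to $w_j^u-w_n$. As in Lemma~\ref{local}, the latter field has the same seminorm at that level as $w^u-w=-w^s$. We get
\[
x^u_{n-4}+x^s_{n+4}\lesssim x_j^u+x_n+x^s_{n'} .
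\]
For large $n$ we have $x_j^u\le3^{-t}x^u_{n-4}$ by (2). Fix $t$ large and let $n'\to\infty$ to obtain (3).\qed

\section{Application to deformations}

\begin{theorem}\label{deform}
Let $f\in\cM$ have irrational rotation number, and let $w\in E^s(f)$ be of class $C^4$. Then there is a curve $f_\tau$ in $\cM$, with $f_0=f$ and initial velocity $w$, along which the signature is constant. Its velocity belongs to $E^s(f_\tau)$ for every $\tau$.
\end{theorem}

\begin{proof}
Let $g\in\cM$ have rotation number $\rho=\rho(f)$, and let $w'\in E^s(g)$. By Lemma~\ref{local}, $w'$ is a uniform limit of fields $\delta\beta_n$ with $\beta_n$ linear near $V$. Conjugating $g$ by $\id+s\beta_n$ gives $g\circ(\id+s\,\delta\beta_n+o(s))$. So for every $\eta>0$ and all small $s>0$,
\begin{equation}\label{sandwich}
\rho\big(g\circ(\id+s(w'-\eta))\big)\le\rho\le\rho\big(g\circ(\id+s(w'+\eta))\big).
\end{equation}
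An irrational rotation number increases strictly under composition with a positive translation. Therefore $1\notin E^s(g)$.

Choose smooth fields $e_1=1,e_2,\dots,e_N$ spanning a complement of $E^s(f)$. Consider the family
\[
g_{\tau,t}=f\circ\Big(\id+\tau w+\sum_it_ie_i\Big),
\]
and let $Z$ be the set of small $(\tau,t)$ with $\rho(g_{\tau,t})=\rho$. The constant in \eqref{apriori} is uniform on $Z$. By \eqref{coh} and weak compactness, the union of the spaces $E^s(g_{\tau,t})$ is closed in $Z\times C^3$. Hence near the origin these spaces meet the $t$-directions trivially.

They all have codimension $N$. So at each point of $Z$ near the origin there is a unique vector $(1,\dot t)$ whose velocity is stable. This vector depends continuously on the point and equals $(1,0)$ at the origin. By \eqref{sandwich}, a step of length $s$ along $\pm(1,\dot t)$ can be brought back to $Z$ by changing $t_1$ by $o(s)$.

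Nagumo's theorem \cite{Na} states that a continuous vector field which is tangent, in this sense, to a locally closed subset of $\RR^{N+1}$ has an integral curve in that subset through each point. Let $f_\tau$ be such a curve through $f$.

We claim that critical relations persist along $f_\tau$. Suppose that $f_{\tau_1}^{m+1}v_i=v_j$, with no intermediate visit to $V$. Put $\Delta(\tau)=\varphi_\tau f_\tau^m(v_i)-v_j$. For $\tau$ near $\tau_1$ with $\Delta(\tau)\ne0$, let $n$ be the largest level with $f_\tau^{m+1}v_i\in B_n(v_j,4)$. This level is large, so $(v_i,m)$ defines a branch $\Phi$ of level $n$. By Lemma~\ref{real}, $|\Delta|\asymp|\Phi(J_0)|$ and $n\le K\log(1/|\Delta|)$. For the rescaling $u$ of Lemma~\ref{regular},
\[
\Delta'=D\Phi(v_i)\,X^u(v_i)+u_j\Delta/r_j,\qquad |X^u|_{J_0}\le K,\qquad|u_j|\le K\sqrt n .
\]
Hence $|\Delta'|\le K|\Delta|\log(1/|\Delta|)$. By Osgood's criterion, $\Delta$ vanishes near $\tau_1$.

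Every critical relation is a concatenation of relations of this kind. So each one holds on a set of parameters that is both open and closed. The cyclic order of the points $f_\tau^lv_i$ is therefore independent of $\tau$. By unique ergodicity, so are the numbers $\mu[v_i,v_{i+1})$.
\end{proof}

\end{document}
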